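\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\allowdisplaybreaks[3]
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Rea}{\operatorname{Re}}

\title{\bf Exact conditions for the convergence and growth of sums $\sum c_k f(n_kx)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a periodic function of mean zero which has bounded variation or belongs to Lip\,(1/2). We prove that $\sum c_kf(n_kx)$ converges almost everywhere for every increasing sequence of integers $(n_k)$ as soon as $\sum c_k^2(\log\log k)^2<\infty$. Previously one needed an exponent $\gamma>2$ for bounded variation and $\gamma>4$ for Lip\,(1/2). In both classes our condition is exact, even for $n_k=k$: a monotone weight guarantees convergence if and only if it is $\gg(\log\log k)^2$. We also find the exact integral test for the growth of $\sum_{k\le N}f(n_kx)$. It shows that the exponent $3/2$ in the bound $(N\log N)^{1/2}(\log\log N)^{3/2+\varepsilon}$ of Lewko and Radziwi\l\l{} cannot be lowered, which disproves the conjecture that the right exponent is $1/2$.
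\end{abstract}

\section{Introduction}

Throughout, $f$ is a real measurable function with
\begin{equation}\label{f}
f(x+1)=f(x),\qquad \int_0^1f(x)\,dx=0,\qquad \|f\|<\infty,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(0,1)$, and $(n_k)$ is a strictly increasing sequence of positive integers. We ask which real coefficients make the series
\begin{equation}\label{series}
\sum_{k=1}^\infty c_kf(n_kx)
\end{equation}
converge almost everywhere. For sines and cosines $\sum c_k^2<\infty$ is enough, by Carleson \cite{ca}, and Gaposhkin \cite{ga} extended this to Lip\,$(\alpha)$, $\alpha>1/2$. The extension fails for the class BV of functions of bounded variation (Nikishin \cite{ni}) and for Lip\,(1/2) (Berkes \cite{be97}). In these two classes the relevant conditions have the form
\begin{equation}\label{gamma}
\sum_{k\ge3}c_k^2(\log\log k)^\gamma<\infty .
\end{equation}
Berkes \cite{be} proved that $\gamma>4$ suffices for $f\in$ BV. He also showed that for $f(x)=\{x\}-1/2$ no weight which is $o((\log\log k)^2)$ works for all $(n_k)$. Aistleitner, Berkes and Seip \cite{abs} obtained the sufficiency of $\gamma>4$ for Lip\,(1/2) as well, but their counterexample in that class has $\log\log\log k$ in place of $\log\log k$. Lewko and Radziwi\l\l{} \cite{lr} then showed that $\gamma>2$ suffices for $f\in$ BV.

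These results do not decide the case $\gamma=2$, and they leave a wide gap for Lip\,(1/2). Moreover, the counterexamples use very sparse sequences $(n_k)$, so they do not give the same lower bound for $\sum c_kf(kx)$. For that series we know only of the corresponding lower bound for norm convergence, see \cite{absw,hi}. Our first theorem settles all three points. Put $L(k)=\log\log(k+15)$, so that $L(k)\ge1$, and consider the condition
\begin{equation}\label{mod}
\|f(\cdot+h)-f\|\le B|h|^{1/2}\qquad(h\in\mathbb R).
\end{equation}
It holds, with a suitable $B$, for every $f$ in BV or in Lip\,(1/2).

\bigskip\noindent
{\bf Theorem 1.} {\it
{\rm(a)} Let $f$ satisfy \eqref{f} and \eqref{mod}, and let $\sum c_k^2L(k)^2<\infty$. Then for every $(n_k)$ the series \eqref{series} converges a.e., and
\begin{equation}\label{max}
\Big\|\sup_{N\ge1}\Big|\sum_{k=1}^Nc_kf(n_kx)\Big|\,\Big\|\le CB\Big(\sum_{k=1}^\infty c_k^2L(k)^2\Big)^{1/2}
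\end{equation}
with an absolute constant $C$.

{\rm(b)} Let $f\in{\rm BV}$ satisfy \eqref{f} and have a jump at some rational point. Let $w$ be positive and non-decreasing with $\liminf_{k\to\infty}w(k)/L(k)^2=0$. Then there are real $c_k$ with $\sum c_k^2w(k)<\infty$ such that the partial sums of $\sum c_kf(kx)$ are unbounded a.e. There is also a function $f_0\in{\rm Lip}\,(1/2)$, satisfying \eqref{f} and independent of $w$, for which the same is true.}

\bigskip
Thus, in either class, a positive non-decreasing $w$ is a Weyl multiplier for a.e.\ convergence if and only if $w(k)\gg L(k)^2$. It makes no difference whether we admit all $(n_k)$ or only $n_k=k$. Part (b) applies, for example, to $\{x\}-1/2$, to $\operatorname{sgn}\sin2\pi x$ and to the centered indicator of a proper subinterval of $[0,1]$ with a rational endpoint. The survey \cite[Section 3]{abt} says in passing that $\gamma=2$ is not sufficient in \eqref{gamma}. The counterexamples quoted there do not reach this case, and part (a) corrects that remark.

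We turn to the growth of
$$S_N(x)=\sum_{k=1}^Nf(n_kx).$$
Baker's discrepancy estimate \cite{ba} gives $S_N\ll N^{1/2}(\log N)^{3/2+\varepsilon}$ a.e.\ for $f\in$ BV. This was improved to
\begin{equation}\label{beta}
S_N(x)\ll(N\log N)^{1/2}(\log\log N)^{\beta}\qquad\text{a.e.}
\end{equation}
with any $\beta>5/2$ in \cite{be,abs} (in \cite{abs} also for Lip\,(1/2)), and with any $\beta>3/2$ for BV in \cite{lr}. By Berkes and Philipp \cite{bp}, \eqref{beta} can fail for $\beta=1/2$, already for $f(x)=\cos2\pi x$. The conjecture that $1/2$ is the optimal exponent for BV is stated in \cite{lr}, after the corollary containing \eqref{beta}. We show that it is false.

\bigskip\noindent
{\bf Theorem 2.} {\it Let $\psi$ be positive and non-decreasing. If
\begin{equation}\label{test}
\sum_{N=1}^\infty\frac{L(N)^2}{\psi(N)^2}<\infty,
\end{equation}
then $S_N=o(\psi(N))$ a.e.\ for every $f$ satisfying \eqref{f} and \eqref{mod} and every $(n_k)$. If the series in \eqref{test} diverges, then for each of the functions in Theorem 1\,{\rm(b)}, including $f_0$, there is a sequence $(n_k)$ such that
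$$\limsup_{N\to\infty}\frac{|S_N(x)|}{\psi(N)}=\infty\qquad\text{a.e.}$$}

In particular, \eqref{beta} holds for all $(n_k)$ and all $f\in$ BV, or all $f\in$ Lip\,(1/2), precisely when $\beta>3/2$. The optimal bounds in these classes exceed the trigonometric ones by one factor $\log\log N$. Taking $f(x)=\{x\}-1/2$ and using Koksma's inequality \cite[p.~143]{kn}, we also obtain a sequence $(n_k)$ for which the discrepancy $D_N$ of $\{n_1x\},\dots,\{n_Nx\}$ satisfies
$$\limsup_{N\to\infty}\frac{ND_N}{(N\log N)^{1/2}(\log\log N)^{3/2}}=\infty\qquad\text{a.e.}$$
This improves the lower bound coming from \cite{bp} by a factor $\log\log N$. The optimal power of $\log N$ in the discrepancy problem remains open.

Several of our tools come from earlier work. Splitting the Fourier series of $f$ by the largest prime factor of the frequency, and estimating the part with large primes through a random multiplicative function, are ideas of Lewko and Radziwi\l\l{} \cite{lr}. We add a second splitting, by the size of the frequency. It arranges the blocks of \eqref{series} into families with ordered spectra, and this is what reaches $\gamma=2$. In the lower bounds we use the divisor sets of G\'al \cite{gal} and, as in \cite{be}, sums of nearly independent copies of them. Arithmetic progressions were used in \cite{bp} to produce rare large values. The main point in Theorem 2 is that, with three-dimensional progressions, this effect and G\'al's effect can be made to multiply.

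\section{Proofs}

Write $e(x)=e^{2\pi ix}$, $\T=\mathbb R/\mathbb Z$ and $a_j=\widehat f(j)$, and let $\lambda$ be Lebesgue measure on $\T$ or on a power of $\T$. Let $P(j)$ be the largest prime factor of $j$, with $P(1)=1$, and let $\Omega(j)$ count the prime factors of $j$ with multiplicity. By $X(n)$ we denote the completely multiplicative random function whose values at the primes are independent and uniform on the unit circle; the $X(n)$ are orthonormal. We fix the scales
$$q_l=2^{2^l},\qquad y_l=q_l^8=2^{2^{l+3}}\qquad(l\ge0).$$
Implied constants are absolute in Lemmas 1 and 2 and in the proof of Theorem 1\,(a). Elsewhere they may depend on $f$.

The only deep result we need is the Carleson--Hunt inequality \cite{ca,hu}: for any finite complex sequence $(b_m)$,
\begin{equation}\label{CH}
\Big\|\max_M\Big|\sum_{m=1}^Mb_me(mx)\Big|\,\Big\|\ll\Big(\sum_m|b_m|^2\Big)^{1/2}.
\end{equation}
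We also use the Paley--Zygmund inequality in the form
\begin{equation}\label{PZ}
\mathbb P\big(Z^2>\tfrac14\E Z^2\big)\ge\frac9{16}\,\frac{(\E Z^2)^2}{\E Z^4}.
\end{equation}
Condition \eqref{mod} says that $\sum_j(2-2\cos2\pi jh)|a_j|^2\le B^2|h|$. Averaging over $0<h<1/J$ gives
\begin{equation}\label{tail}
\sum_{|j|\ge J}|a_j|^2\le B^2/J\qquad(J\ge1).
\end{equation}

\medskip\noindent
{\bf Lemma 1.} {\it Assume \eqref{tail}, and let $y\ge e^4$, $\eta=1/\log y$, $J\ge1$. Then
\begin{equation}\label{two}
\sum_{P(j)\le y}j^{\eta-1}\ll\log y,\qquad\sum_{j\ge J}|a_j|^2j^{1-\eta}\ll B^2J^{-\eta}\log y,
\end{equation}
and
\begin{equation}\label{smooth}
\sum_{j\ge J,\ P(j)\le y}|a_j|\ll BJ^{-\eta/2}\log y .
\end{equation}}

\noindent{\bf Proof.} For $p\le y$ we have $p^\eta=1+O(\eta\log p)$. By Mertens' estimates the logarithm of the first sum is therefore $\sum_{p\le y}p^{\eta-1}+O(1)=\log\log y+O(1)$. By \eqref{tail}, the range $2^sJ\le j<2^{s+1}J$ contributes at most $2B^2(2^sJ)^{-\eta}$ to the second sum, and $\sum_{s\ge0}2^{-s\eta}\ll1/\eta$. This proves \eqref{two}, and \eqref{smooth} follows by the Cauchy--Schwarz inequality. \qed

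\medskip
For $a_j=O(1/j)$, an estimate of the following type is in \cite{lr}. We need it under the weaker assumption \eqref{tail}.

\medskip\noindent
{\bf Lemma 2.} {\it Assume \eqref{tail}. Let $q\ge2$ be an integer, $y=q^8$ and
$$f^{(y)}(x)=\sum_{j\ge1,\ P(j)>y}a_je(jx).$$
If $n_1,\dots,n_N$ are distinct positive integers and $N\le2^q$, then
$$\Big\|\max_{M\le N}\Big|\sum_{k=1}^Mc_kf^{(y)}(n_kx)\Big|\,\Big\|\ll B\,\frac{\log q}{q}\Big(\sum_{k=1}^Nc_k^2\Big)^{1/2}.$$}

\noindent{\bf Proof.} We first show that
\begin{equation}\label{nomax}
\Big\|\sum_{k=1}^Nc_kf^{(y)}(n_kx)\Big\|\ll B\,\frac{\log q}{q^2}\Big(\sum_{k=1}^Nc_k^2\Big)^{1/2}.
\end{equation}
We may assume that $\sum c_k^2=1$ and, by truncation, that only finitely many $a_j$ are nonzero. Put $D=\sum c_kX(n_k)$ and $F=\sum_{P(j)>y}a_jX(j)$, and write $\|Y\|_p=(\E|Y|^p)^{1/p}$. By orthonormality the left side of \eqref{nomax} equals $\|DF\|_2$. Since $\|D\|_2=1$ and $|D|\le N^{1/2}$, H\"older's inequality gives
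$$\|DF\|_2\le\|D\|_{2q/(q-1)}\|F\|_{2q}\le N^{1/(2q)}\|F\|_{2q}\le\sqrt2\,\|F\|_{2q}.$$
For finite sums we have the known hypercontractive inequality (cf.\ \cite{bay})
\begin{equation}\label{hyp}
\Big\|\sum_tb_tX(t)\Big\|_{2q}^2\le\sum_t|b_t|^2q^{\Omega(t)}.
\end{equation}
Indeed, the coefficient of $X(m)$ in $(\sum b_tX(t))^q$ is a sum of at most $q^{\Omega(m)}$ products $b_{t_1}\cdots b_{t_q}$ with $t_1\cdots t_q=m$. Applying the Cauchy--Schwarz inequality to each coefficient and summing over $m$ gives \eqref{hyp}.

Every $j$ with $P(j)>y$ factors uniquely as $j=st$, where $P(s)\le y$, $t>y$, and all prime factors of $t$ exceed $y$. Thus $F=\sum_sX(s)F_s$ with $F_s=\sum_ta_{st}X(t)$. As $\eta=1/\log y\le1/4$, we have $q^{\Omega(t)}\le t^{1/8}\le y^{-1/2}t^{1-\eta}$. Hence by \eqref{hyp} and \eqref{two},
$$\|F\|_{2q}\le\sum_s\|F_s\|_{2q}\le\Big(\sum_ss^{\eta-1}\Big)^{1/2}\Big(y^{-1/2}\sum_{s,t}|a_{st}|^2(st)^{1-\eta}\Big)^{1/2}\ll By^{-1/4}\log y .$$
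This proves \eqref{nomax}.

Each interval $\{1,\dots,M\}$ is a disjoint union of dyadic intervals of integers, with at most one of each length $1,2,\dots,2^q$. So the maximum in the lemma is at most a sum of $q+1$ square functions, one for each length. Applying \eqref{nomax} to every dyadic interval, we see that the norm of each square function is bounded by a constant times the right side of \eqref{nomax}. The lemma follows. \qed

\medskip
The next two lemmas provide the arithmetic input for the lower bounds. For $l\ge1$ let
$$\phi_l(t)=\Big(1-\Big|\frac{4\log t}{\log y_l}-3\Big|\Big)_+ .$$
This function vanishes outside $(y_{l-1},y_l)$. A function $f$ satisfying \eqref{f} and \eqref{mod} will be called {\it resonant} if there are $\delta>0$ and positive integers $d,v$, with every prime factor of $d$ dividing $v$, such that the following holds. For every large $l$ there is a completely multiplicative $\chi$, $|\chi|=1$, with
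\begin{equation}\label{res}
\Big|\sum_{j\ge1,\ (j,v)=1}a_{dj}\chi(j)\phi_l(j)\Big|\ge\delta\log y_l .
\end{equation}

\medskip\noindent
{\bf Lemma 3.} {\it Every $f\in{\rm BV}$ which satisfies \eqref{f} and has a jump at a rational point is resonant. There is also a resonant $f_0\in{\rm Lip}\,(1/2)$.}

\medskip\noindent{\bf Proof.} Let $f\in$ BV have a jump at $u/v$, and let $\mu=df$, a finite signed measure on $\T$. Then $a_n=\widehat\mu(n)/(2\pi in)$, the sequence $\widehat\mu(n)$ is bounded, and by dominated convergence
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N\widehat\mu(n)e(n\alpha)=\mu(\{\alpha\})\qquad(\alpha\in\T).$$
In particular the product of $\widehat\mu(n)$ with any periodic sequence has a mean value. For $d$ composed of primes dividing $v$, and a Dirichlet character $\chi$ modulo $v$, let $\kappa(d,\chi)$ be the mean value of $\widehat\mu(dj)\chi(j)$, $j\ge1$.

Suppose that all $\kappa(d,\chi)$ vanish. On the integers $j$ coprime to $v$, the function $e(dju/v)$ is a linear combination of characters modulo $v$. Hence $\widehat\mu(n)e(nu/v)$ has mean zero on each of the sets $\{dj:(j,v)=1\}$. These sets partition $\mathbb N$ and their densities add up to $1$. Since $\widehat\mu$ is bounded, it follows that $\mu(\{u/v\})=0$, a contradiction.

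So $\kappa=\kappa(d,\chi)\ne0$ for some $d$ and $\chi$. As $(\phi_l(t)/t)'\ll t^{-2}$, partial summation gives
$$\sum_{j\ge1}\frac{\widehat\mu(dj)\chi(j)}{j}\,\phi_l(j)=\kappa\int_1^\infty\phi_l(t)\frac{dt}t+o(\log y_l)=\Big(\frac\kappa4+o(1)\Big)\log y_l .$$
This is \eqref{res}, once we redefine $\chi(p)=1$ for the primes $p\mid v$.

We now construct $f_0$. Let $V_s$ be the trigonometric polynomial with $\widehat V_s(j)=(1-|2^{1-s}j-3|)_+$. It is a modulated Fej\'er kernel, so $\int_0^1|V_s|=1$, and its frequencies lie in $(2^s,2^{s+1})$. For $l\ge1$ and $2^{l+2}\le s<2^{l+3}$ put
$$U_s(x)=\sum_j\widehat V_s(j)\phi_l(j)X(j)e(-jx),\qquad\sigma_s^2=\sum_j\widehat V_s(j)^2\phi_l(j)^2.$$
The equations $j_1+j_2=j_3+j_4$ and $j_1j_2=j_3j_4$ force $\{j_1,j_2\}=\{j_3,j_4\}$. Therefore $\E\int|U_s|^4\le2\sigma_s^4$, while $\E\int|U_s|^2=\sigma_s^2$. By H\"older's inequality $\E\int|U_s|\ge\sigma_s/\sqrt2$. If $5\cdot2^l\le s<7\cdot2^l$, then $\phi_l\ge1/2$ on $[2^s,2^{s+1}]$, so $\sigma_s\gg2^{s/2}$. Hence for each $l$ we can fix a realization $\chi_l$ of $X$ for which
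\begin{equation}\label{Us}
\sum_{2^{l+2}\le s<2^{l+3}}2^{-s/2}\int_0^1|U_s|\,dx\gg2^l .
\end{equation}
With these realizations, choose measurable $\zeta_s$ on $\T$ such that $|\zeta_s|\le1$ and $\zeta_sU_s=|U_s|$, and set
$$f_0=2\Rea\sum_{s\ge8}2^{-s/2}\,\zeta_s*V_s .$$
The $s$-th term has mean zero, degree less than $2^{s+1}$ and size $O(2^{-s/2})$. By Bernstein's inequality
$$|f_0(x+h)-f_0(x)|\ll\sum_s2^{-s/2}\min(1,2^s|h|)\ll|h|^{1/2}.$$
For $s\ge8$ and $2^s\le j<2^{s+1}$ we have $\widehat f_0(j)=2^{-s/2}\widehat\zeta_s(j)\widehat V_s(j)$. Thus $\sum_{j\ge1}\widehat f_0(j)\chi_l(j)\phi_l(j)$ equals the left side of \eqref{Us}, and \eqref{res} holds with $d=v=1$. \qed

\medskip\noindent
{\bf Lemma 4.} {\it Let $f$ be resonant. For every large integer $K$ there are nonempty finite sets $G,S\subset\mathbb N$ such that $G\subset[1,K]$, $|G|\ll|S|\le|G|$, and the function $H(x)=\sum_{g\in G}f(gx)$ satisfies
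$$|\widehat H(m)|\gg L(K)\qquad(m\in S).$$}

\noindent{\bf Proof.} Let $y=y_l$, where $l$ is the largest integer with $4^{2y_l^3}\le K$. Then $\log y\asymp L(K)$, and $y\ge v$ for large $K$. Let $\mathcal J$ be the set of $j$ with $P(j)\le y$ and $(j,v)=1$. By \eqref{smooth},
\begin{equation}\label{abs}
\sum_{j\in\mathcal J}|a_{dj}|\ll\log y,\qquad\sum_{j\in\mathcal J,\ j>2^y}|a_{dj}|=o(1).
\end{equation}
The triangle function is the Fourier transform of a probability density. Hence
$$\phi_l(j)=\int_{\mathbb R} j^{i\tau}y^{-3i\tau/4}\Phi(\tau)\,d\tau$$
with a probability density $\Phi$. Insert this in \eqref{res}, where only $j\in\mathcal J$ contribute. After replacing $\chi(j)$ by $\chi(j)j^{i\tau}$ for a suitable $\tau$, we get
\begin{equation}\label{res2}
\Big|\sum_{j\in\mathcal J}a_{dj}\chi(j)\Big|\ge\delta\log y .
\end{equation}

Let $\Pi$ be the product of the primes $p\le y$ not dividing $v$, so that $\Pi\le4^y$. Let $\mathcal D\subset[1,K]$ be the set of divisors of $\Pi^{2y^2}$, and let $\mathcal D_0$ consist of the elements of $\mathcal D$ divisible by $\Pi^y$. Then
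$$|\mathcal D_0|/|\mathcal D|\ge\Big(1-\frac y{2y^2+1}\Big)^y\ge\frac12 .$$
Every $m\in\mathcal D_0$ is divisible by all $j\in\mathcal J$ with $j\le2^y$, and all divisors of $m$ lie in $\mathcal J$. So \eqref{abs} and \eqref{res2} give
\begin{equation}\label{res3}
\Big|\sum_{j\mid m}a_{dj}\chi(j)\Big|\ge\frac\delta2\log y\qquad(m\in\mathcal D_0).
\end{equation}

Put $G_\theta=\{g\in\mathcal D:\Rea(\overline{\chi(g)}e^{-i\theta})>0\}$ and $H_\theta(x)=\sum_{g\in G_\theta}f(gx)$. The elements of $\mathcal D$ are coprime to $d$, and hence
$$\widehat H_\theta(dm)=\sum_{g\in G_\theta,\ g\mid m}a_{dm/g}\qquad(m\in\mathcal D_0).$$
For $|z|=1$ we have $z=\frac12\int_0^{2\pi}e^{i\theta}{\bf1}\{\Rea(ze^{-i\theta})>0\}\,d\theta$. Therefore
$$\frac12\int_0^{2\pi}e^{i\theta}\widehat H_\theta(dm)\,d\theta=\sum_{g\mid m}\overline{\chi(g)}\,a_{dm/g}=\overline{\chi(m)}\sum_{j\mid m}a_{dj}\chi(j).$$
By \eqref{res3} there is a $\theta$ with
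$$\sum_{m\in\mathcal D_0}|\widehat H_\theta(dm)|\ge\frac\delta{2\pi}|\mathcal D_0|\log y.$$
Each term is $\ll\log y$ by \eqref{abs}, so $\gg|\mathcal D|$ of the terms are at least $(\delta/4\pi)\log y$. Take $G=G_\theta$ and let $S$ consist of the corresponding numbers $dm$, discarding some of them if necessary to ensure $|S|\le|G|$. \qed

\medskip
The last lemma is a standard device for joining blocks.

\medskip\noindent
{\bf Lemma 5.} {\it Given measurable sets $A_1,\dots,A_{s-1}\subset\T$, there is a $Q_0$ such that for every integer $Q\ge Q_0$ and every measurable $A\subset\T$, the set $A_s=\{x:Qx\in A\}$ satisfies
\begin{equation}\label{mix}
|\lambda(A_t\cap A_s)-\lambda(A_t)\lambda(A_s)|\le s^{-3}\qquad(t<s).
\end{equation}
If \eqref{mix} holds for all $s$ and $\sum\lambda(A_s)=\infty$, then almost every $x$ lies in infinitely many $A_s$.}

\medskip\noindent{\bf Proof.} By Parseval's formula and the Cauchy--Schwarz inequality, the left side of \eqref{mix} is at most $(\sum_{|j|\ge Q}|\widehat{{\bf1}}_{A_t}(j)|^2)^{1/2}$. This bound does not depend on $A$ and tends to $0$ as $Q\to\infty$. Under \eqref{mix} the variance of $\sum_{s\le n}{\bf1}_{A_s}$ is at most its mean plus $O(1)$, so the second assertion follows from Chebyshev's inequality. \qed

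\bigskip\noindent
{\bf Proof of Theorem 1.} We begin with (b). By Lemma 3 we may assume that $f$ is bounded and resonant. We claim that there is a constant $c>0$ such that for every large $K$ there are real $b_n$, $n\le K^{13}$, with
\begin{equation}\label{block}
\sum_nb_n^2\le1,\qquad\lambda\Big\{x:\Big|\sum_nb_nf(nx)\Big|\ge cL(K)\Big\}\ge\frac1{50}.
\end{equation}
Take $G$ and $H$ from Lemma 4 and put $\sigma=\|H\|$. Then $\sigma^2\gg|G|L(K)^2$, so $\sigma\ge1$ for large $K$. We have $|H|\ll K$ and $\|H(\cdot+h)-H\|\ll K^{3/2}|h|^{1/2}$. Hence $Y=H^2-\sigma^2$ satisfies \eqref{f} and \eqref{mod} with a constant $B'\ll K^{5/2}$.

Let $R=K^{12}$ and split the Fourier series of $Y$ at $J=R^{1/2}$. By \eqref{tail},
$$\Big\|\sum_{r=1}^RY(rx)\Big\|\le R^{1/2}\sum_{0<|j|<J}|\widehat Y(j)|+RB'J^{-1/2}\ll B'R^{3/4}=o(R).$$
Consequently $\|R^{-1}\sum_{r\le R}H(rx)^2\|\le2\sigma^2$ for large $K$. Let $\varepsilon_1,\dots,\varepsilon_R$ be independent uniform random signs, and put
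$$F(x)=R^{-1/2}\sum_{r=1}^R\varepsilon_rH(rx)=\sum_{n\le K^{13}}\beta_nf(nx),\qquad\beta_n=R^{-1/2}\sum_{\substack{g\in G,\ r\le R\\ gr=n}}\varepsilon_r .$$
Then $\E\sum\beta_n^2=|G|$, $\E\int F^2=\sigma^2$, and
$$\E\int_0^1F^4\,dx\le3\Big\|R^{-1}\sum_{r=1}^RH(rx)^2\Big\|^2\le12\sigma^4.$$
By \eqref{PZ} on the product space, $\E\,\lambda\{|F|>\sigma/2\}\ge3/64>1/25$. On the other hand $\mathbb P(\sum\beta_n^2>50|G|)\le1/50$. So some choice of signs gives both $\sum\beta_n^2\le50|G|$ and $\lambda\{|F|>\sigma/2\}\ge1/50$. This proves \eqref{block}, with $b_n=\beta_n(50|G|)^{-1/2}$.

We now define integers $0=M_0<M_1<\dots$, coefficients $c_k$ and sets $A_s$ by induction. At step $s$, first choose $Q_s>M_{s-1}$ as large as Lemma 5 requires. Then choose $M_s$ such that $w(M_s)\le8^{-s}L(M_s)^2$, and so large that $K=\lfloor(M_s/Q_s)^{1/13}\rfloor$ is admissible in \eqref{block} and $L(K)\ge L(M_s)/2$. With the $b_n$ from \eqref{block}, put
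$$c_{Q_sn}=2^sb_n/L(M_s)\qquad(n\le K^{13}),$$
and let $c_k=0$ for the remaining $k\in(M_{s-1},M_s]$. Let $A_s$ be the set of $x$ for which $Q_sx$ lies in the set in \eqref{block}. Then $\lambda(A_s)\ge1/50$ and
$$\sum_{M_{s-1}<k\le M_s}c_k^2w(k)\le2^{-s},\qquad\Big|\sum_{M_{s-1}<k\le M_s}c_kf(kx)\Big|\ge c\,2^{s-1}\quad(x\in A_s).$$
By Lemma 5 almost every $x$ lies in infinitely many $A_s$, and (b) follows.

\medskip
We pass to (a). It is enough to prove \eqref{max} when only finitely many $c_k$ are nonzero. The general case then follows by monotone convergence, and applying \eqref{max} to the tails of the series gives convergence a.e. We normalize $B=1$.

Divide the indices $k$ into the blocks $I_0=[1,2^{q_0}]$ and $I_l=(2^{q_{l-1}},2^{q_l}]$, $l\ge1$. On $I_l$ we have $L(k)\asymp2^l$. Thus, putting $C_l^2=\sum_{k\in I_l}c_k^2$, we have
$$\Sigma^2:=\sum_{l\ge0}4^lC_l^2\asymp\sum_kc_k^2L(k)^2 .$$
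Divide the frequencies $j\ge1$ into $J_0=[1,y_0]$ and $J_m=(y_{m-1},y_m]$, $m\ge1$, and let $J_m$ be empty for $m<0$. Put
$$p_{l,m}(x)=\sum_{j\in J_m,\ P(j)\le y_l}a_je(jx),\qquad\alpha_{l,m}=\sum_{j\in J_m,\ P(j)\le y_l}|a_j| .$$
For $0\le m\le l$, \eqref{smooth} with $y=y_m$ and $J=1$ gives $\alpha_{l,m}\ll2^m$. For $m>l$, \eqref{smooth} with $y=y_l$ and $J=y_{m-1}$ gives $\alpha_{l,m}\ll2^l\exp(-2^{m-l-2})$. In all cases
\begin{equation}\label{alpha}
\alpha_{l,l+h}\ll2^{l-|h|}\qquad(l\ge0,\ h\in\mathbb Z).
\end{equation}
For $k\in I_l$ we use the decomposition
\begin{equation}\label{dec}
f(n_kx)=2\Rea\Big(f^{(y_l)}(n_kx)+\sum_{h\in\mathbb Z}p_{l,l+h}(n_kx)\Big)\qquad\text{a.e.}
\end{equation}
Apply Lemma 2 with $q=q_l$ to each block $I_l$. The terms $f^{(y_l)}$ then contribute
$$\ll\sum_l\frac{\log q_l}{q_l}\,C_l\ll\Sigma$$
to the left side of \eqref{max}.

Now fix $h$ and put
$$Z_l(x)=\sum_{k\in I_l}c_kp_{l,l+h}(n_kx),\qquad Z_l^*(x)=\max_M\Big|\sum_{k\in I_l,\ k\le M}c_kp_{l,l+h}(n_kx)\Big| .$$
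For each $j$ the numbers $jn_k$ increase with $k$. So \eqref{CH}, applied for each $j$ separately, and \eqref{alpha} give
\begin{equation}\label{Zl}
\|Z_l\|\le\|Z_l^*\|\ll\alpha_{l,l+h}C_l\ll2^{-|h|}2^lC_l .
\end{equation}
The frequencies of $Z_l$ have the form $jn_k$ with $j\in J_{l+h}$ and $k\in I_l$. When $l$ increases, both factors increase. Hence for $l<l'$ every frequency of $Z_l$ is smaller than every frequency of $Z_{l'}$. It follows that the sums $Z_0+\dots+Z_n$ are partial sums of a single trigonometric polynomial, whose squared norm is $\sum\|Z_l\|^2$. A second application of \eqref{CH} yields
$$\Big\|\sup_n|Z_0+\dots+Z_n|\Big\|\ll\Big(\sum_l\|Z_l\|^2\Big)^{1/2}\ll2^{-|h|}\Sigma .$$
A partial sum over $k\le N$ consists of complete blocks and at most one incomplete block. The incomplete block is at most $(\sum_l(Z_l^*)^2)^{1/2}$ in absolute value, and by \eqref{Zl} this function has norm $\ll2^{-|h|}\Sigma$. So the terms of \eqref{dec} with a given $h$ contribute $\ll2^{-|h|}\Sigma$ to the left side of \eqref{max}. Summation over $h$ completes the proof. \qed

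\bigskip\noindent
{\bf Proof of Theorem 2.} If \eqref{test} holds, then $\psi(k)\to\infty$, and $\sum f(n_kx)/\psi(k)$ converges a.e.\ by Theorem 1\,(a). Kronecker's lemma gives $S_N=o(\psi(N))$ a.e.

For the converse, let $f$ be one of the functions in Theorem 1\,(b). It is resonant and bounded, and it has at most countably many discontinuities. We first prove that there is a $c>0$ with the following property: for every large $N$ and every $1\le T\le\log N$ there is a set $\mathcal N\subset\mathbb N$ with $|\mathcal N|\le N$ and
\begin{equation}\label{large}
\lambda\Big\{x:\Big|\sum_{n\in\mathcal N}f(nx)\Big|>cT\sqrt N\,L(N)\Big\}\ge\frac c{T^2}.
\end{equation}
Apply Lemma 4 with $K=\lfloor N^{1/5}\rfloor$, and put
$$M=\big\lceil(|G|T^2)^{1/3}\big\rceil,\qquad R=\Big\lfloor\frac N{|G|M^3}\Big\rfloor .$$
Then $|G|T^2\le M^3\le8|G|T^2$, and for large $N$ we have $R\ge N/(2|G|M^3)\ge N^{1/2}$. For $\xi\in\T^3$ and $\theta\in\T$ let
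$$W(\xi,\theta)=\sum_{\nu}H(\theta+\nu\cdot\xi),$$
where $\nu$ runs over $\{0,\dots,M-1\}^3$. As a function of $\theta$, this has mean zero and variance
\begin{equation}\label{V}
V(\xi)=\sum_{m\ne0}|\widehat H(m)|^2\Big|\sum_\nu e(m\,\nu\cdot\xi)\Big|^2 .
\end{equation}
Let $\langle t\rangle$ be the distance from $t$ to the nearest integer, let $\rho=1/(20M)$, and set
$$E_m=\{\xi\in\T^3:\langle m\xi_i\rangle\le\rho\ \text{ for }i=1,2,3\},\qquad E=\bigcup_{m\in S}E_m .$$
On $E_m$ we have $\langle m\,\nu\cdot\xi\rangle<1/6$ for all $\nu$, so the inner sum in \eqref{V} has real part at least $M^3/2$. Hence
\begin{equation}\label{Vlow}
V(\xi)\gg M^6L(N)^2\qquad(\xi\in E).
\end{equation}

We next estimate $\lambda(E)$. Clearly $\lambda(E_m)=8\rho^3$. Let $m/m'$ equal $a/b$ or $b/a$, where $a\le b$ and $(a,b)=1$. The set $\{t:\langle bt\rangle\le\rho\}$ consists of $b$ intervals of length $2\rho/b$, centered at the points $r/b$. Such an interval meets $\{t:\langle at\rangle\le\rho\}$ only if $\langle ar/b\rangle\le2\rho$, and this holds for at most $4\rho b+1$ residues $r$. Since multiplication by $\gcd(m,m')$ preserves measure, we obtain
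$$\lambda(E_m\cap E_{m'})\le(8\rho^2+2\rho/b)^3 .$$
For given $m$ and $b$ there are at most $2b$ choices of $m'$. Also $|S|\rho^3\le|G|/M^3\le1$. Therefore
$$\sum_{m,m'\in S}\lambda(E_m\cap E_{m'})\ll|S|^2\rho^6+|S|\rho^3\sum_{b\ge1}b^{-2}\ll|S|\rho^3 .$$
(The convergence of the sum over $b$ is the reason for working in three dimensions.) By the Cauchy--Schwarz inequality,
\begin{equation}\label{E}
\lambda(E)\ge\frac{\big(\sum_{m\in S}\lambda(E_m)\big)^2}{\sum_{m,m'\in S}\lambda(E_m\cap E_{m'})}\gg|S|\rho^3\gg\frac{|G|}{M^3}\gg T^{-2}.
\end{equation}

On $\T^{3+R}$ consider the function
$$Z(\xi,\theta_1,\dots,\theta_R)=\sum_{r=1}^RW(\xi,\theta_r).$$
Fix $\xi\in E$. Then $Z$ is a sum of $R$ independent centered random variables with variance $V=V(\xi)$. We have $\sup W^2\ll N^{2/5}M^6$, so by \eqref{Vlow} and $R\ge N^{1/2}$ we get $\sup W^2\le RV$ for large $N$. Thus
$$\E Z^2=RV,\qquad\E Z^4\le3R^2V^2+RV\sup W^2\le4R^2V^2,$$
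and by \eqref{PZ}, $Z^2>RV/4$ with probability at least $1/8$. Moreover,
$$RV\gg\frac N{|G|M^3}\,M^6L(N)^2\ge NT^2L(N)^2 .$$
Integrating over $\xi\in E$ and using \eqref{E}, we find a constant $c>0$ such that
\begin{equation}\label{Z}
\lambda\big\{|Z|>cT\sqrt N\,L(N)\big\}\ge2cT^{-2}.
\end{equation}

Let $x$ be uniform on $\T$ and let the integer $Q$ tend to infinity. The distribution of $(Qx,Q^2x,\dots,Q^{R+3}x)$ converges weakly to Lebesgue measure on $\T^{3+R}$, because any fixed nontrivial character has mean zero once $Q$ is large. The function $Z$ is continuous at almost every point, since $f$ has countably many discontinuities and each argument $g(\theta_r+\nu\cdot\xi)$ is uniformly distributed. Hence $Z(Qx,\dots,Q^{R+3}x)$ converges to $Z$ in distribution. This function of $x$ is the sum of $f(nx)$ over the $|G|M^3R\le N$ numbers
$$n=g\,(Q^{3+r}+\nu_1Q+\nu_2Q^2+\nu_3Q^3),\qquad g\in G,\quad1\le r\le R,\quad0\le\nu_i<M .$$
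These are distinct as polynomials in $Q$, and so they are distinct integers for large $Q$. Thus \eqref{Z} implies \eqref{large}.

\medskip
Now suppose that the series in \eqref{test} diverges, and put
$$t_s=\frac{\psi(2^{s+1})}{2^{s/2}L(2^s)}.$$
Since $\psi$ is monotone, the terms with $2^{s+1}\le N<2^{s+2}$ contribute $\ll t_s^{-2}$ to that series. Hence $\sum t_s^{-2}=\infty$. Choose $\omega_s\to\infty$ so slowly that $\sum(\omega_st_s)^{-2}=\infty$, and let $T_s=\max(1,\omega_st_s)$. Then $\sum T_s^{-2}=\infty$. Call $s$ good if $T_s\le\log2^s$ and $N=2^s$ is large enough for \eqref{large}. The other $s$ contribute a finite amount to $\sum T_s^{-2}$, so the sum over good $s$ diverges. For good $s$ let $\mathcal N_s$ be the set in \eqref{large} for $N=2^s$ and $T=T_s$.

Start with $n_1=1$, $n_2=2$, and suppose that $n_k$ has been defined for $k\le2^s$ and that $A_1,\dots,A_{s-1}$ have been chosen. If $s$ is good, choose $Q_s>n_{2^s}$ as large as Lemma 5 requires. Let the next $|\mathcal N_s|$ terms of the sequence be the numbers $Q_sn$, $n\in\mathcal N_s$, in increasing order, and let $A_s$ be the set of $x$ for which $Q_sx$ lies in the set in \eqref{large}. If $s$ is not good, let $A_s=\emptyset$. In both cases continue the sequence up to the index $2^{s+1}$ in any increasing way.

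Then \eqref{mix} holds and $\sum\lambda(A_s)=\infty$, so almost every $x$ lies in infinitely many $A_s$. For $x\in A_s$,
$$\big|S_{2^s+|\mathcal N_s|}(x)-S_{2^s}(x)\big|>cT_s2^{s/2}L(2^s)\ge c\,\omega_s\psi(2^{s+1}).$$
Hence $|S_N(x)|\ge\frac12c\,\omega_s\psi(N)$ for some $N\in[2^s,2^{s+1}]$. Since $\omega_s\to\infty$, the theorem follows. \qed

\end{document}
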